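\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}
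\numberwithin{equation}{section}

\title{A continuum of blow-up rates for the supercritical\\ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the focusing nonlinear Schr\"odinger equation in dimension $1$, $2$ or $3$, with any $L^2$ supercritical and $H^1$ subcritical power, we construct $H^1$ solutions which blow up at time $0$ with $\|\nabla u(t)\|_{L^2}\sim C|t|^{-\alpha}$, for every $\alpha$ in an open interval whose lower end is the self-similar exponent. For the 3d cubic equation, this interval is $(1/4,3/5)$. These solutions are the quasi-classical weak collapses found formally by Zakharov and Kuznetsov. The number of their unstable directions tends to infinity at the blow-up time. We therefore replace the finite-dimensional topological argument used for supercritical multi-solitons by a duality argument, based on a virial estimate in Lagrangian coordinates.
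\end{abstract}

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation}

Let $d\in\{1,2,3\}$. This paper is about the focusing equation
\begin{equation}\label{eq:NLS}\tag{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
in the range $0<s_c<1$, where $s_c=\frac d2-\frac2{p-1}$. This means $p>5$ if $d=1$, $p>3$ if $d=2$, and $\frac73<p<5$ if $d=3$. The Cauchy problem is locally well-posed in $H^1$, with uniqueness in $C(I,H^1)$, and the solutions conserve
\[
M(u)=\int|u|^2\quad\mbox{(mass)},\qquad E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}\quad\mbox{(energy)};
\]
see \cite{Caz}. The scaling $u\mapsto\lambda^{\frac2{p-1}}u(\lambda^2t,\lambda x)$ preserves the equation and the norms of $\dot H^{s_c}$ and $L^{p_c}$, where $p_c=\frac{d(p-1)}2$. A solution which blows up at a finite time $T$ satisfies
\begin{equation}\label{eq:lower}
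\|\nabla u(t)\|_{L^2}\geq C(T-t)^{-\frac{1-s_c}2},
\end{equation}
and this lower bound is called the \emph{self-similar rate}.

In this range solitons are unstable, and their instability produces special solutions. Duyckaerts and Roudenko \cite{DR} found solutions converging to one soliton, C\^ote, Martel and Merle \cite{CMM} constructed multi-solitons, and Combet \cite{Co} showed in dimension $1$ that $N$ given solitons carry an $N$-parameter family of multi-solitons. In \cite{CMM,Co}, an approximate solution is turned into an exact one by an energy estimate, and the finitely many unstable directions are handled by Brouwer's theorem. Here we carry out a construction of this kind when the number of unstable directions is unbounded, and obtain new blow-up dynamics.

\subsection{Blow-up solutions}

Solutions with negative energy and finite variance blow up \cite{Gl}, and for $s_c\leq1/2$ the assumption on the variance was recently removed \cite{Ya,Half}. Such arguments do not describe the singularity. The main known descriptions are the following.
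\begin{itemize}
\item \emph{Self-similar blow-up.} For small $s_c$, Merle, Rapha\"el and Szeftel \cite{MRS1} constructed a stable regime with the rate \eqref{eq:lower}; see also \cite{BMR,Li}. For the 3d cubic equation, self-similar profiles were obtained with computer assistance in \cite{DS,DF}.
\item \emph{Rings.} If $d\geq2$, a soliton of a lower-dimensional equation can concentrate on a ring. For particular powers, standing rings give the log-log rate \cite{Ra,HR,Zw}. For $p<5$, collapsing rings give one power rate, equal to $(T-t)^{-2/3}$ for the 3d cubic equation \cite{MRS2,HPR}.
\item \emph{The critical norm.} For radial solutions with $d\geq2$ and $p<5$, the $L^{p_c}$ norm grows at least like a power of $|\log(T-t)|$ \cite{MR}.
\end{itemize}
For a given equation, these constructions provide finitely many rates, and in dimension $1$ only the self-similar one. Continua of rates are known for energy critical problems since \cite{KST}, but we know of no such result for $0<s_c<1$.

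Other regimes were proposed in 1986 by Zakharov and Kuznetsov \cite{ZK} for the 3d cubic equation. Write $u=ae^{i\phi}$ and neglect the quantum pressure $\Delta a/a$. This gives the focusing Euler system
\begin{equation}\label{eq:Euler}
\partial_ta+2\nabla\phi\cdot\nabla a+a\Delta\phi=0,\qquad\partial_t\phi+|\nabla\phi|^2=a^{p-1}.
\end{equation}
For a self-similar solution of \eqref{eq:Euler} concentrating at the scale $|t|^\beta$ as $t\uparrow0$, the neglected term is small if $\beta<1/2$, and the mass of the core tends to zero if
\[
\beta>\beta_*=\frac4{4+d(p-1)}.
\]
The interval $(\beta_*,1/2)$ is nonempty exactly when $s_c>0$.

The difficulty is that \eqref{eq:Euler} is elliptic. With $c^2=(p-1)a^{p-1}$, a perturbation of wave number $|k|<c$ grows at the rate $|k|\sqrt{c^2-|k|^2}$. The core thus contains about $|t|^{2\beta-1}$ unstable radial modes, and between $2t$ and $t$ they are amplified by factors as large as $\exp(C|t|^{2\beta-1})$. The approximation of \eqref{eq:NLS} by \eqref{eq:Euler} has been justified for analytic data and short times \cite{Ge,Th}. In the \emph{defocusing} energy supercritical case, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained blow-up from Euler implosions. There the limit system is hyperbolic, and only finitely many directions are unstable.

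\subsection{Main result and outline of the paper}

We prove that all these regimes occur.

\begin{theo}\label{th:main}
Let $d\in\{1,2,3\}$, $0<s_c<1$ and $\beta_*<\beta<\frac12$. Set
\[
\gamma=\frac{4(1-\beta)}{(p-1)\beta}\in\Big(\frac4{p-1},d\Big),\qquad\alpha=\frac{p+1}{p-1}(1-\beta)-\frac{d\beta}2.
\]
There exist real analytic radial functions $P>0$ and $\Phi$ on $\R^d$, a time $t_1<0$, and a radial solution $u\in C([t_1,0),H^{3/2}(\R^d))$ of \eqref{eq:NLS} such that, as $t\uparrow0$:
\begin{enumerate}[(i)]
\item for every $s\in(2d/\gamma,+\infty)$,
\[
\Big\||t|^{\frac{2(1-\beta)}{p-1}}u(t,|t|^\beta\,\cdot\,)-Pe^{i|t|^{2\beta-1}\Phi}\Big\|_{L^s}\longrightarrow0;
\]
\item $\|\nabla u(t)\|_{L^2}\sim C_1|t|^{-\alpha}$ and $\|u(t)\|_{L^{p_c}}\sim C_2|t|^{-\frac{2(1-2\beta)}{p-1}}$, with $C_1,C_2>0$;
\item $u(t)$ converges in $L^2$ to a function $u^*$ such that $|u^*(x)|\sim C_3|x|^{-\gamma/2}$ as $x\to0$, with $C_3>0$.
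\end{enumerate}
Moreover, for every $N\geq1$, there is a family of such solutions indexed by $(A_1,\ldots,A_N)\in\R^N$, with the same $\beta$, $P$ and $\Phi$, no two of which coincide near $t=0$.
\end{theo}

Letting $\beta$ run over $(\beta_*,1/2)$, we obtain the following statement.

\begin{cor}
Every exponent $\alpha$ with $\frac{1-s_c}2<\alpha<\frac{d(p-1)}{4+d(p-1)}$ is the blow-up rate of an $H^1$ solution of \eqref{eq:NLS}. This interval is $\big(\frac{p+3}{4(p-1)},\frac{p-1}{p+3}\big)$ if $d=1$, and $\big(\frac14,\frac35\big)$ if $d=p=3$.
\end{cor}

\begin{rem}
For $\beta<\beta_*$, the behavior (i) would contradict the conservation of mass. The endpoint $\beta=\beta_*$ is the strong collapse of \cite{ZK}, in which a positive mass concentrates at a point, and we do not treat it. We claim no stability. As in \cite{Co}, we prove existence and multiplicity, but no classification.
\end{rem}

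In Section \ref{sec:prelim}, we solve \eqref{eq:Euler} by the phase plane reduction of gas dynamics \cite{Se}, and correct the result into an approximate solution of \eqref{eq:NLS} of arbitrarily high order.

In Section \ref{sec:constr}, we pass to an exact solution. The key point is Proposition \ref{th:inverse}: \emph{although the linearized flow grows faster than any power of $|t|^{-1}$, the linearized operator has a right inverse which loses only a fixed power of the distance to the singular point.} No initial or final condition is prescribed. As in the theory of local solvability \cite{Ho}, the inverse comes by duality from an estimate on functions with compact support in time, and such functions cannot follow an unstable mode.

This estimate is of virial (Morawetz) type. It rests on one observation: an oscillating wave of the linearized equation is never at rest relative to the fluid, so that the Lagrangian coordinate of the Euler flow provides a weight with the right monotonicity. The lower order terms are removed by a compactness-uniqueness argument, which uses the ellipticity of \eqref{eq:Euler}.

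\section{Preliminary results}\label{sec:prelim}

\begin{notation}
The numbers $d,p,\beta$ are fixed from now on.
\begin{enumerate}[(a)]
\item We set $\sigma=\frac{p-1}2$, $\kappa=\frac1\beta-2>0$, $\nu=1-\frac\gamma d>0$ and $B=\frac2\beta>4$.
\item We write $r=|x|$ and $\jx=(1+r^2)^{1/2}$. A radial vector field is identified with its radial component. For a complex-valued function $\psi$, we write $\psi_1=\re\psi$ and $\psi_2=\im\psi$.
\item Let $\Pi=\{t\leq0\}\setminus\{(0,0)\}\subset\R^{1+d}$. We denote by $\cH^k$ the set of real radial functions, analytic near every point of $\Pi$, such that $f(\lambda^{1/\beta}t,\lambda x)=\lambda^kf(t,x)$ for $\lambda>0$.
\item The function $\varrho>0$ is defined on $\R^{1+d}\setminus\{0\}$ by $r^2\varrho^{-2}+t^2\varrho^{-2/\beta}=1$. It belongs to $\cH^1$, is comparable to $r+|t|^\beta$, and satisfies $\varrho\geq r$ and $\varrho_r\geq0$. We set $\ell=\Theta(\varrho)$, where $\Theta$ is smooth, nondecreasing, equal to the identity on $[0,1]$ and constant on $[2,+\infty)$. In particular $\ell$ is constant for $r\geq2$.
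\item We write $f\in\cS^k$ if $|\partial_t^i\nabla^jf|\leq C_{ij}\ell^{k-i/\beta-j}$ on $\Pi\cap\{t\geq-1\}$ for all $i,j$. Elements of $\cH^k$ satisfy these bounds for bounded $r$.
\item $\zeta_R(r)$ is a smooth nondecreasing function, equal to $0$ for $r\leq R$ and to $1$ for $r\geq R+1$.
\item $C_0$ denotes constants which depend only on $d,p,\beta$. Constants denoted by $C$ may depend on other parameters.
\end{enumerate}
\end{notation}

\subsection{Self-similar solutions of the focusing Euler system}

\begin{prop}\label{th:euler}
System \eqref{eq:Euler} has a solution $a_0\in\cH^{-\gamma/2}$, $\phi_0\in\cH^{-\kappa}$, with $a_0>0$ on $\Pi$. Moreover, setting $v_0=2\nabla\phi_0$, there is a function $\mu$ such that $\mu_t+v_0\mu_r=0$, and $\mu/r$ and $\mu_r$ are positive elements of $\cH^{\nu-1}$.
\end{prop}

\begin{proof}
We first find $v_0$ and $c_0^2=(p-1)a_0^{p-1}$ such that
\begin{equation}\label{eq:vc}
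\partial_tv_0+v_0\partial_rv_0=\sigma^{-1}\partial_rc_0^2,\qquad\partial_tc_0^2+v_0\partial_rc_0^2+\sigma c_0^2\dv v_0=0.
\end{equation}
For $t<0$, take $v_0=\frac xtV(\xi)$ and $c_0^2=\frac{r^2}{t^2}S(\xi)$, where $y=x/|t|^\beta$ and $\xi=\log|y|$. Then \eqref{eq:vc} reads
\[
(V-\beta)V'-\sigma^{-1}S'=V(1-V)+2\sigma^{-1}S,\qquad\sigma SV'+(V-\beta)S'=(2+\sigma d)(\beta_*-V)S.
\]
Set $V_c=\frac{2(1-\beta)}{\sigma d}$, so that $0<V_c<\beta_*<\beta$. Solving for the derivatives, we get
\begin{equation}\label{eq:plane}
V'=\frac{dS(V_c-V)-(\beta-V)V(1-V)}{(\beta-V)^2+S},\qquad
\frac{S'}S=-\frac{(2+\sigma d)(\beta-V)(\beta_*-V)+\sigma V(1-V)+2S}{(\beta-V)^2+S}.
\end{equation}

\emph{Step 1: near $x=0$.} In the variables $V$ and $\Sigma=1/S$, the system is analytic near $(V_c,0)$, which is a saddle with eigenvalues $-d$ and $2$. Its unstable manifold is an analytic curve
\[
V=V_c-\tfrac1{d+2}(\beta-V_c)V_c(1-V_c)\Sigma+O(\Sigma^2),
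\]
on which the equation $\Sigma'=2\Sigma+O(\Sigma^2)$ is analytically conjugate to its linear part. Hence there is a solution for which $V$ and $\Sigma/|y|^2>0$ are analytic functions of $|y|^2$ near $0$, and $0<V<V_c$ for small $y\neq0$. The corresponding $v_0$ and $c_0>0$ are analytic near $x=0$.

\emph{Step 2: all $t<0$.} The strip $\{0<V<V_c,\ S>0\}$ is forward invariant, because $V'>0$ when $V=0$, and $V'<0$ when $V=V_c$. In this strip the denominators in \eqref{eq:plane} are at least $(\beta-V_c)^2$, and $S'/S\leq-1/C_0$. So the solution is global, and $S$ decays exponentially as $\xi\to+\infty$. Then $V'\leq-V/C_0+C_0S$ for large $\xi$, and $V$ decays exponentially too.

\emph{Step 3: near $t=0$.} Near $(V,S)=(0,0)$, we have $V'=-V/\beta+R_1$ and $S'/S=-2/\beta+R_2$, where $R_1$ is a combination of $V^2$ and $S$, and $R_2$ is a combination of $V$ and $S$, with analytic coefficients. Set $z=e^{-\xi/\beta}=-t/r^{1/\beta}$, $V=z\tilde V$ and $S=z^2\tilde S$. Since $R_2$ is integrable in $\xi$, $\log\tilde S$ is bounded as $z\to0$. By Gronwall's lemma, so is $\tilde V$. They solve
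\[
\partial_z\tilde V=-\beta R_1/z^2,\qquad\partial_z\log\tilde S=-\beta R_2/z,
\]
and the right-hand sides are analytic in $(z,\tilde V,\tilde S)$, including at $z=0$. Thus $\tilde V$ and $\tilde S>0$ extend analytically across $z=0$, and so do $v_0=-r^{1-1/\beta}\tilde V$ and $c_0^2=r^{2-2/\beta}\tilde S$.

\emph{Step 4: the functions $\phi_0$ and $\mu$.} By \eqref{eq:vc}, the form $(a_0^{p-1}-\frac14|v_0|^2)\,dt+\frac12v_0\cdot dx$ is closed. Its Lie derivative along $t\partial_t+\beta x\cdot\nabla$ is $2\beta-1$ times itself. By Cartan's formula, it is the differential of
\[
\phi_0=\tfrac1{2\beta-1}\Big[t\big(a_0^{p-1}-\tfrac14|v_0|^2\big)+\tfrac\beta2x\cdot v_0\Big]\in\cH^{-\kappa},
\]
and \eqref{eq:Euler} follows. For $t<0$, define $\mu\geq0$ by $\mu^d=\int_0^ra_0^2(t,r')r'^{\,d-1}dr'$. The first equation of \eqref{eq:Euler} gives $\mu_t+v_0\mu_r=0$. As $\mu^d$ is homogeneous of degree $d-\gamma$,
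\[
(d-\gamma)\mu^d=(r\partial_r+\beta^{-1}t\partial_t)\mu^d=r^da_0^2(1-V/\beta).
\]
Since $V\in\cH^0$ and $V\leq V_c<\beta$, the function $\mu/r$ is a positive element of $\cH^{\nu-1}$. The same is true of $\mu_r=d^{-1}(r/\mu)^{d-1}a_0^2$.
\end{proof}

We keep the notation $c_0$, which is a positive element of $\cH^{1-1/\beta}$. We also set $G_0=\Delta a_0/a_0\in\cH^{-2}$, and $\dot f=\partial_tf+v_0\cdot\nabla f$.

\subsection{Approximate solutions}

With real functions $a\geq0$ and $\phi$, we associate
\begin{gather*}
v=2\nabla\phi,\qquad c^2=(p-1)a^{p-1},\qquad G=\partial_t\phi+|\nabla\phi|^2-a^{p-1},\\
D=\partial_t+v\cdot\nabla+\tfrac12\dv v,\qquad\Omega=iDa+\Delta a-Ga.
\end{gather*}
The error of $ae^{i\phi}$ in \eqref{eq:NLS} is $\Omega e^{i\phi}$. We fix a radial cutoff $\chi\geq0$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$, such that $\chi$ and $\chi^{p-1}$ are smooth.

\begin{prop}\label{th:approx}
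Let $J\geq1$ and $A_1,\ldots,A_J\in\R$. For $1\leq j\leq J$, there exist $b_j\in\cH^{2j\kappa}$ and $\phi_j\in\cH^{(2j-1)\kappa}$, depending only on $A_1,\ldots,A_j$ and with $\phi_j(-1,0)=A_j$, such that
\[
a=\chi a_0e^{b_1+\cdots+b_J},\qquad\phi=\chi\cdot(\phi_0+\cdots+\phi_J)
\]
satisfy $\Omega\in\cS^{2J\kappa-2-\gamma/2}$. Moreover, $v\in\cS^{1-1/\beta}$, $c^2\in\cS^{2-2/\beta}$ and $G\in\cS^{-2}$ vanish for $r\geq2$, and for $r\leq2$,
\begin{equation}\label{eq:close}
v-v_0\in\cS^{-1},\qquad c^2-c_0^2\in\cS^{-2},\qquad G-G_0\in\cS^{2\kappa-2}.
\end{equation}
\end{prop}

\begin{proof}
Only the region $r\leq1$ has to be considered. There $\Omega=a(iE^a-E^\phi)$, with
\[
E^a=\partial_t\log a+2\nabla\phi\cdot\nabla\log a+\Delta\phi,\qquad E^\phi=G-\Delta\log a-|\nabla\log a|^2.
\]
Expand $a^{p-1}$ by Taylor's formula and sort the terms by degree. The terms of lowest degree vanish by \eqref{eq:Euler}. Modulo $\cS^{2J\kappa-2}$, $E^a$ and $E^\phi$ are then the sums over $1\leq j\leq J$ of
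\[
\dot b_j+a_0^{-2}\dv(a_0^2\nabla\phi_j)-f_j\in\cH^{(2j-1)\kappa-2}\quad\mbox{and}\quad\dot\phi_j-c_0^2b_j-g_j\in\cH^{(2j-2)\kappa-2},
\]
where $f_j$ and $g_j$ involve only functions of index less than $j$. We cancel these terms by induction. Taking $b_j=c_0^{-2}(\dot\phi_j-g_j)$, we have to solve
\begin{equation}\label{eq:phij}
(\partial_t+v_0\cdot\nabla)(c_0^{-2}\dot\phi_j)+a_0^{-2}\dv(a_0^2\nabla\phi_j)=\tilde f_j\in\cH^{(2j-1)\kappa-2}.
\end{equation}
Let $k=(2j-1)\kappa$, and write $\phi_j=|t|^{\beta k}\Psi(X)$ with $X=|y|^2$. Then \eqref{eq:phij} becomes
\[
4X(1+X\theta_2)\Psi''+(2d+X\theta_1)\Psi'+\theta_0\Psi=\theta,
\]
where $\theta,\theta_0,\theta_1,\theta_2$ are analytic on $[0,+\infty)$ and $\theta_2\geq0$. The only singular point is $X=0$, and it is regular singular. In the recursion for the Taylor coefficients, the coefficient of index $i+1$ is multiplied by $(i+1)(4i+2d)\neq0$. So there is a solution, analytic on $[0,+\infty)$, with $\Psi(0)=A_j$.

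Near $t=0$, write $\phi_j=r^k\tilde\Psi(z)$ with $z=-t/r^{1/\beta}$. Then \eqref{eq:phij} is a linear differential equation in $z$ with analytic coefficients, whose leading coefficient at $z=0$ is $1/\tilde S(0)>0$. Hence $\tilde\Psi$ extends analytically across $z=0$, and $\phi_j\in\cH^k$. The estimates \eqref{eq:close} follow from the degrees of $b_j$ and $\phi_j$, and from $G=E^\phi+\Delta a/a$.
\end{proof}

\subsection{Classical results}

We set $F(z)=|z|^{p-1}z$, and we note that $p>7/3$. We use the following facts.

\begin{prop}\label{th:classical}
\begin{enumerate}[(i)]
\item \emph{(Local smoothing in dual form \cite{CS,BK}.)} Let $I$ be an interval of length at most $1$, $\tau\in\bar I$ and $s\in\{0,1\}$. The solution of $(i\partial_t+\Delta)z=f+g$ belongs to $C(\bar I,H^{s+1/2})$ and satisfies
\[
\|z\|_{L^\infty H^{s+1/2}}\leq C_0\big(\|z(\tau)\|_{H^{s+1/2}}+\|\jx f\|_{L^2H^s}+\|g\|_{L^2H^{s+1/2}}\big),
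\]
whenever the right-hand side is finite.
\item \emph{(Unique continuation \cite{Ar}.)} A solution of a homogeneous linear elliptic equation of second order, with smooth real coefficients on a connected open set, is zero if it vanishes on a nonempty open subset.
\item \emph{(\cite{St}, \cite[Chapter 5]{RS}.)} For radial $z$, one has $|z(x)|\leq C_0r^{-\frac{d-1}2}\|z\|_{H^1}$. For any $z$, one has $\|F(z)\|_{H^{3/2}}\leq C_0\|z\|_{L^\infty}^{p-1}\|z\|_{H^{3/2}}$.
\end{enumerate}
\end{prop}

\section{Construction of the blow-up solutions}\label{sec:constr}

Theorem \ref{th:main} reduces to the existence of an exact solution close to the approximate one.

\begin{prop}\label{th:princ}
Let $N\geq1$ and $(A_1,\ldots,A_N)\in\R^N$. There exist $J\geq N$, $m\geq2N\kappa+1$, $t_1<0$ and a radial function $w$ with $\ell^{-m}w\in C([t_1,0],H^{3/2})$, such that $u=(a+w)e^{i\phi}$ solves \eqref{eq:NLS} on $[t_1,0)$. Here $a$ and $\phi$ are given by Proposition \ref{th:approx}, with $A_j=0$ for $j>N$.
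\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main} assuming Proposition \ref{th:princ}]
Set $P=a_0(-1,\cdot)$ and $\Phi=\phi_0(-1,\cdot)$. We have
\[
|ae^{i\phi}-a_0e^{i\phi_0}|\leq Ca_0\min(\varrho^\kappa,1).
\]
For $2d/\gamma<s<+\infty$, $P$ belongs to $L^s$, and $w(t)$ is bounded in $L^s$ by Sobolev embedding. After rescaling, $w$ contributes $O(|t|^{\beta(\gamma/2-d/s)})$, and (i) follows by dominated convergence.

Since $2d/\gamma<p_c<p+1$, (i) gives the equivalent of $\|u(t)\|_{L^{p_c}}$, as well as $\int|u(t)|^{p+1}\sim|t|^{-2\alpha}\int P^{p+1}$. The conservation of energy then gives (ii).

Next, $a\leq Cr^{-\gamma/2}\mathbf 1_{r\leq2}\in L^2$, so $u(t)$ converges in $L^2$ to $u^*=(a(0)+w(0))e^{i\phi(0)}$. By Proposition \ref{th:classical} (iii),
\begin{equation}\label{eq:wpoint}
|w|\leq C\ell^mr^{-1}\quad\mbox{for }r\leq1,
\end{equation}
and (iii) follows.

Finally, take two different sets of parameters, and let $j$ be the first index with $A_j\neq A_j'$. On the set $r=\delta|t|^\beta$, with $\delta>0$ small and fixed, $|\phi_j-\phi_j'|$ is comparable to $\ell^{(2j-1)\kappa}$. So $|ae^{i\phi}-a'e^{i\phi'}|$ is comparable to $\ell^{(2j-1)\kappa-\gamma/2}$ there as $t\uparrow0$, whereas $|w|+|w'|\leq C\ell^{2N\kappa}$ by \eqref{eq:wpoint}. The two solutions are therefore different.
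\end{proof}

It remains to prove Proposition \ref{th:princ}. The proof depends on a large integer $K$, and we set
\begin{equation}\label{eq:n}
n=\tfrac12\big((2K+1)\nu-1\big),\qquad m=n-3B.
\end{equation}
We work on an interval $I=(t_0,0)$ with $-1<t_0<0$. From now on, $\langle f,g\rangle=\re\iint_{I\times\R^d}f\bar g$, the norm $\|\cdot\|$ is that of $L^2(I\times\R^d)$, and all time norms are taken on $I$.

\subsection{Equation of $w$}

The function $(a+w)e^{i\phi}$ solves \eqref{eq:NLS} if and only if
\begin{equation}\label{eq:w}
\cL w+\cN(w)+\Omega=0,
\end{equation}
where
\[
\cL w=iDw+\Delta w+c^2w_1-Gw,\qquad\cN(w)=F(a+w)-F(a)-F'(a)w.
\]
Here $F'$ is the real differential, so that $F'(a)w=a^{p-1}w+c^2w_1$. The operator $D$ is real and skew-symmetric, and hence $\cL$ is symmetric for $\langle\cdot,\cdot\rangle$. The equation $\cL\psi=g$ means
\begin{equation}\label{eq:system}
g_1=-D\psi_2+\Delta\psi_1+(c^2-G)\psi_1,\qquad g_2=D\psi_1+\Delta\psi_2-G\psi_2.
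\end{equation}
For $r\geq2$, we have $\cL=i\partial_t+\Delta$ and $\cN(w)=F(w)$.

\subsection{Fixed point argument assuming a right inverse}

Let $Y$ be the real Hilbert space of pairs $f=(f^\flat,f^\sharp)$ of radial functions on $I\times\R^d$, supported respectively in $\{r\leq4\}$ and $\{r\geq3\}$, with the norm
\[
\|f\|_Y^2=\|\ell^{-n}f^\flat\|_{L^2H^1}^2+\|f^\sharp\|_{L^2H^{3/2}}^2.
\]

\begin{prop}\label{th:inverse}
There exists $K_0$, depending only on $d,p,\beta$, with the following property. For every $K\geq K_0$ and every $(a,\phi)$ given by Proposition \ref{th:approx}, there exist $t_0$, $C$ and a linear map $f\mapsto w$, defined on $Y$, such that $w$ is radial and
\[
\cL w=f^\flat+f^\sharp,\qquad\|\ell^{-m}w\|_{C(\bar I,H^{3/2})}\leq C\|f\|_Y.
\]
\end{prop}

It matters that $K_0$ does not depend on $J$, because $J$ is chosen after $K$.

\begin{proof}[Proof of Proposition \ref{th:princ} assuming Proposition \ref{th:inverse}]
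By \eqref{eq:n}, we can fix $K\geq K_0$ such that $m\geq2N\kappa+2$ and $\frac43m\geq n+3p+4$. We then fix $J\geq N$ with $2J\kappa\geq n+5$, so that $(\Omega,0)\in Y$.

Let $w=\ell^mz$ be radial, with $\|z\|_{L^\infty H^{3/2}}\leq1$. As $p>7/3$, $F$ is of class $C^2$ and
\[
|F''(z')-F''(z'')|\leq C(1+|z'|+|z''|)^p|z'-z''|^{1/3}.
\]
We have
\[
\nabla\cN(w)=\big(F'(a+w)-F'(a)\big)\nabla w+\big(F'(a+w)-F'(a)-F''(a)w\big)\nabla a,
\]
and $1+a+|\nabla a|\leq C\ell^{-3}$. It follows that
\[
|\cN(w)|+|\nabla\cN(w)|\leq C\ell^{\frac43m-3(p+1)}(1+|z|)^{p+2}\big(|z|^{4/3}+|z||\nabla z|\big).
\]
The exponent of $\ell$ is at least $n+1$. Since $d\leq3$, the space $H^{3/2}$ embeds in $W^{1,3}$ and in $L^s$ for $2\leq s<+\infty$. Hence $\|\ell^{-n}(1-\zeta_3)\cN(w)\|_{H^1}\leq C\|z\|_{H^{3/2}}^{4/3}$. Moreover, $\zeta_3\cN(w)=\zeta_3F(\zeta_2w)$ is bounded in $H^{3/2}$ by $C\|z\|_{H^{3/2}}^p$, by Proposition \ref{th:classical} (iii).

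For $t_1\in I$ and $f\in Y$, let $w$ be given by Proposition \ref{th:inverse}, and set
\[
\mathcal T(f)=-\big(\mathbf 1_{t>t_1}\Omega+(1-\zeta_3)\cN(w),\ \zeta_3\cN(w)\big).
\]
If $\|f\|_Y\leq\eta$ with $\eta$ small, then $\|\mathcal T(f)\|_Y\leq\|(\mathbf 1_{t>t_1}\Omega,0)\|_Y+C\eta^{4/3}$. We choose $\eta$ small, and then $t_1$ close to $0$, so that $\mathcal T$ maps the closed ball of radius $\eta$ into itself.

This ball is convex, and it is compact and metrizable for the weak topology. If $f_k\rightharpoonup f$ in it, then $w_k\rightharpoonup w$ in $L^2$. On compact subintervals of $I$, $w_k$ is bounded in $L^\infty H^{3/2}$ and $\partial_tw_k$ is bounded in $L^2H^{-1/2}$. So $w_k\to w$ in $L^2_{\rm loc}$, and $\cN(w_k)\to\cN(w)$ locally in measure. As $\mathcal T(f_k)$ is bounded, it converges weakly to $\mathcal T(f)$. By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point, and the corresponding $w$ solves \eqref{eq:w} on $(t_1,0)$.
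\end{proof}

\subsection{Duality argument assuming an a priori estimate}

To obtain a regular $w$ by duality, we need an estimate at negative regularity. For a small $\eps_0\in(0,1)$, we set
\[
\eps=\eps_0\ell^B,\qquad\Lambda\psi=\psi-\Delta(\eps^2\psi)=(\eps^{-2}-\Delta)(\eps^2\psi).
\]
Let $\cD$ be the space of smooth, compactly supported functions of $t\in I$ with values in the radial Schwartz functions. For $t<0$, $\eps$ is smooth, positive, and constant for $r\geq2$. Hence $\Lambda$ is a bijection of $\cD$. The next lemma is an Agmon estimate, proved in Appendix \ref{app}.

\begin{lem}\label{th:agmon}
Fix $t\in I$, and let $\omega>0$ satisfy $|\nabla\omega|\leq\omega/(2\eps)$. Let $(\eps^{-2}-\Delta)z=f_0+\dv f_1$. Assume that $z\in H^1$ and $\omega$ is bounded, or that $z$ is a Schwartz function and $\omega$ has polynomial growth. Then
\[
\|\omega\eps^{-1}z\|_{L^2}+\|\omega\nabla z\|_{L^2}\leq4\big(\|\omega\eps f_0\|_{L^2}+\|\omega f_1\|_{L^2}\big).
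\]
\end{lem}

\begin{prop}\label{th:apriori}
There exists $K_0$, depending only on $d,p,\beta$, with the following property. Let $K\geq K_0$, let $(a,\phi)$ be given by Proposition \ref{th:approx}, and let $\eps_0$ be small enough. There exist $t_0$ and $C$ such that, if $\psi,h\in\cD$ satisfy $\cL\Lambda\psi=\Lambda h$, then
\[
\|\ell^n\jx^{-1}\nabla\psi\|+\|\ell^{n-1}\psi\|+\|\zeta_2\psi\|_{L^\infty H^{1/2}}\leq C\bZ,
\]
where $\bZ=\|\ell^n(1-\zeta_5)h\|+\|\zeta_5h\|_{L^2H^{1/2}}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{th:inverse} assuming Proposition \ref{th:apriori}]
Let $f\in Y$. In this proof, each membership in a space comes with a bound by $C\|f\|_Y$, where $C$ may depend on $\eps_0$ and $t_0$.

\emph{Step 1: a weak solution.} For $\psi\in\cD$, set $h=\Lambda^{-1}\cL\Lambda\psi$. We have
\[
\langle f^\flat+f^\sharp,\Lambda\psi\rangle=\langle f^\flat,\psi\rangle+\langle\nabla f^\flat,\nabla(\eps^2\psi)\rangle+\langle(1-\eps^2\Delta)f^\sharp,\zeta_2\psi\rangle,
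\]
and this is bounded by $C\|f\|_Y\bZ$, by Proposition \ref{th:apriori}. It is thus a bounded linear form of the pair $((1-\zeta_5)h,\zeta_5h)$. We extend it by continuity, and by zero on the orthogonal complement of these pairs. The Riesz theorem gives radial $k^\flat\in\ell^nL^2L^2$ and $k^\sharp\in L^2H^{-1/2}$, depending linearly on $f$, such that
\[
\langle f^\flat+f^\sharp,\Lambda\psi\rangle=\langle\tilde w,h\rangle,\qquad\mbox{where }\tilde w=(1-\zeta_5)k^\flat+\zeta_5k^\sharp.
\]
For almost every $t$, let $w(t)\in H^1$ solve $w-\eps^2\Delta w=\tilde w$. Then $\langle\tilde w,h\rangle=\langle w,\Lambda h\rangle=\langle w,\cL\Lambda\psi\rangle$. Since $\Lambda$ is onto, $\cL$ is symmetric and all the functions are radial, we get $\cL w=f^\flat+f^\sharp$ in the sense of distributions.

\emph{Step 2: regularity in space.} We can write $\zeta_5k^\sharp=f_0+\dv f_1$, with $f_0,f_1\in L^2L^2$ supported in $\{r\geq5\}$. For $\eps_0$ small, Lemma \ref{th:agmon} applies with $\omega=\ell^{-n}\eps$, and shows that $\ell^{-n}w$ and $\ell^{B-n}\nabla w$ are in $L^2L^2$. Set $\hat w=\ell^{2B-n}w$. As $\Delta w=\eps^{-2}(w-\tilde w)$, the distribution $(1-\Delta)\hat w$ is the sum of an element of $L^2L^2$ and of an element of $L^2H^{-1/2}$ supported in $\{r\geq5\}$. Therefore
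\[
\hat w\in L^2H^{3/2},\qquad(1-\zeta_3)\hat w\in L^2H^2.
\]

\emph{Step 3: continuity in time.} The function $z=\ell^{-m}w=\ell^B\hat w$ is in $L^2H^{3/2}$ and satisfies
\[
(i\partial_t+\Delta)z=\big(\ell^{-m}f^\flat+\mathcal R\hat w\big)+\ell^{-m}f^\sharp,
\]
where
\[
\mathcal R=\big([i\partial_t+\Delta,\ell^{-m}]+\ell^{-m}(i\partial_t+\Delta-\cL)\big)\circ\ell^{m+B}.
\]
This is a first order operator in $x$, whose coefficients are supported in $\{r\leq2\}$ and belong to $\cS^{B+2-2/\beta}=\cS^2$. So $\ell^{-m}f^\flat+\mathcal R\hat w$ is in $L^2H^1$ and is supported in $\{r\leq4\}$. We conclude by Proposition \ref{th:classical} (i) with $s=1$, starting from a time $\tau$ at which $\|z(\tau)\|_{H^{3/2}}\leq|t_0|^{-1/2}\|z\|_{L^2H^{3/2}}$.
\end{proof}

\subsection{Proof of Proposition \ref{th:apriori}}

In this section, $C$ may depend on $K$ and on $(a,\phi)$, but not on $\eps_0$ or $t_0$. Recall that $C_0$ depends only on $d,p,\beta$. We fix $\psi,h\in\cD$ with $\cL\Lambda\psi=\Lambda h$, and we set
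\[
g=\cL\psi,\qquad e=g-h.
\]

\subsubsection{A Lagrangian weight}

We need a weight which increases much faster than the coefficients of $\cL$ vary, and whose level sets almost follow the fluid. It is built from the function $\mu$ in Appendix \ref{app}.

\begin{lem}\label{th:weight}
For every integer $K\geq1$, there is a radial function $q\geq0$ with the following properties.
\begin{enumerate}[(i)]
\item The field $\bq=qx/r$ is in $\cS^{2n+1}$, $q_r$ is in $\cS^{2n}$, and $C^{-1}\leq q_r\ell^{-2n}\jx^2\leq C$. For $r\geq3$, $q=Q-1/r$ with a constant $Q\geq1$.
\item For $r\leq2$, one has $q\leq\frac{C_0}K\ell q_r$ and $|q_t+v_0q_r|\leq\frac{C_0}Kc_0q_r$.
\end{enumerate}
\end{lem}

We define
\[
\bM^2=\iint q_r\big(|\nabla\psi|^2+c^2\psi_1^2\big),\qquad\bL=\|\ell^{n-1}\psi\|,\qquad\bF=\|\zeta_2\psi\|_{L^\infty H^{1/2}}.
\]
Our goal is to prove that $\bM+\bL+\bF\leq C\bZ$.

\subsubsection{Virial estimate}

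Let $\cA=\bq\cdot\nabla+\frac12\dv\bq$, which is real and skew-symmetric.

\begin{lem}\label{th:virial}
If $K\geq C_0$, then $\bM^2\leq C_0\big(|\langle g,\cA\psi\rangle|+|\langle g,q_r\bar\psi\rangle|\big)+C\bL^2$.
\end{lem}

\begin{proof}
We have $[D,\cA]=\tilde\bq\cdot\nabla+\frac12\dv\tilde\bq$, where $\tilde\bq=\tilde qx/r$ and $\tilde q=q_t+vq_r-qv_r$. Moreover,
\[
\langle iD\psi,\cA\psi\rangle=\iint\big(D\psi_1\,\cA\psi_2-D\psi_2\,\cA\psi_1\big)=-\iint\psi_1[D,\cA]\psi_2.
\]
We integrate by parts in the other terms of $\langle g,\cA\psi\rangle$. As $\psi$ is radial, we find
\begin{multline}\label{eq:id1}
\iint q_r|\nabla\psi|^2=-\langle g,\cA\psi\rangle-\iint\psi_1\big(\tilde q\,\partial_r\psi_2+\tfrac12(\dv\tilde\bq)\psi_2\big)\\
-\frac12\iint q(c^2)_r\psi_1^2+\iint\big(\tfrac14\Delta\dv\bq+\tfrac12qG_r\big)|\psi|^2.
\end{multline}
Next, $\langle g,q_r\bar\psi\rangle=\iint q_r(g_1\psi_1-g_2\psi_2)$, and $\psi_1D\psi_2+\psi_2D\psi_1=\partial_t(\psi_1\psi_2)+\dv(v\psi_1\psi_2)$. So \eqref{eq:system} gives
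\begin{multline}\label{eq:id2}
\iint q_r\big(c^2\psi_1^2+|\nabla\psi_2|^2-|\nabla\psi_1|^2\big)=\langle g,q_r\bar\psi\rangle-\iint(\partial_tq_r+v\cdot\nabla q_r)\psi_1\psi_2\\
-\iint\big(\tfrac12\Delta q_r-q_rG\big)(\psi_1^2-\psi_2^2).
\end{multline}

For $r\leq2$, homogeneity and \eqref{eq:close} give $c_0\leq c+C\ell^{-1}$ and
\[
|v-v_0|\leq C\ell^{-1},\qquad|v_r|\leq C_0c_0\ell^{-1}+C\ell^{-2},\qquad|(c^2)_r|\leq C_0c_0^2\ell^{-1}+C\ell^{-3}.
\]
For $r\geq2$ we have $v=c=G=0$, and for $r\geq3$ we also have $q_t=0$. By Lemma \ref{th:weight} (ii), we thus have everywhere
\[
|\tilde q|\leq\Big(\frac{C_0}Kc+C\ell^{-1}\Big)q_r,\qquad|q(c^2)_r|\leq\frac{C_0}Kq_rc^2+C\ell^{2n-2}.
\]
By Lemma \ref{th:weight} (i), and since $\ell^{1-1/\beta}\leq C(c+\ell^{-1})$,
\begin{gather*}
|\dv\tilde\bq|+|\partial_tq_r+v\cdot\nabla q_r|\leq C(c+\ell^{-1})\ell^{-1}q_r,\\
|\Delta\dv\bq|+|qG_r|+|\Delta q_r|+|q_rG|\leq C\ell^{2n-2}.
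\end{gather*}
Adding twice \eqref{eq:id1} to \eqref{eq:id2}, we obtain
\[
\bM^2\leq2|\langle g,\cA\psi\rangle|+|\langle g,q_r\bar\psi\rangle|+\frac{C_0}K\bM^2+C\bL(\bM+\bL),
\]
and the lemma follows.
\end{proof}

\subsubsection{Control of the commutator}

We set $\omega=(q^2/q_r+K^{-2}\ell^2q_r)^{1/2}$. By Lemma \ref{th:weight},
\begin{equation}\label{eq:omega}
C^{-1}\leq\frac\omega{\ell^{n+1}\jx}\leq C,\qquad|\nabla\omega|\leq C\frac\omega\ell,\qquad q\leq\omega\sqrt{q_r},\qquad\omega\leq\frac{C_0}K\ell\sqrt{q_r}\ \mbox{ for }r\leq2.
\end{equation}

\begin{lem}\label{th:comm}
For $\eps_0$ small enough, $\|\omega e\|\leq\big(\frac{C_0}K+C\eps_0\big)\bM+C\bL$.
\end{lem}

\begin{proof}
We have $\Lambda e=\Lambda\cL\psi-\cL\Lambda\psi=[\cL,\Delta\circ\eps^2]\psi$. The Laplacian in $\cL$ contributes
\[
[\Delta,\Delta\circ\eps^2]\psi=\Delta(\eps^2\Gamma)=\Gamma-\Lambda\Gamma,\qquad\mbox{where }\Gamma=\eps^{-2}[\Delta,\eps^2]\psi,
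\]
and $|\Gamma|\leq C_0(\ell^{-1}|\nabla\psi|+\ell^{-2}|\psi|)\mathbf 1_{r\leq2}$.

The operator $\cL-\Delta$ is the sum of $i\partial_t+iv\cdot\nabla$ and of a matrix potential in $\cS^{2-B}$. So $[\cL-\Delta,\Delta\circ\eps^2]$ is a differential operator in $x$ of order two, supported in $\{r\leq2\}$, in which the derivatives of order $j$ have coefficients in $\eps_0^2\cS^{B+j}$. Its value on $\psi$ can be written $f_0+\dv f_1$, with
\[
|f_0|+|f_1|\leq C\eps_0\,\eps\,(|\psi|+|\nabla\psi|)\mathbf 1_{r\leq2}.
\]
We have obtained
\[
(\eps^{-2}-\Delta)\big(\eps^2(e+\Gamma)\big)=\Gamma+f_0+\dv f_1.
\]
For $\eps_0$ small, Lemma \ref{th:agmon} applies with the weight $\omega/\eps$, and gives
\[
\|\omega e\|\leq5\|\omega\Gamma\|+4\|\omega f_0\|+4\|\omega\eps^{-1}f_1\|.
\]
We conclude by the last bound in \eqref{eq:omega}.
\end{proof}

\subsubsection{Estimate up to lower order terms}

Since $\cL=i\partial_t+\Delta$ for $r\geq2$, we have
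\[
(i\partial_t+\Delta)(\zeta_2\psi)=\big(\zeta_2(1-\zeta_5)h+\zeta_2e+[\Delta,\zeta_2]\psi\big)+\zeta_5h.
\]
Proposition \ref{th:classical} (i) with $s=0$ and $\tau=t_0$, together with Lemma \ref{th:comm}, gives
\begin{equation}\label{eq:far}
\bF\leq C(\bM+\bL+\bZ).
\end{equation}
We now insert $g=e+h$ in Lemma \ref{th:virial}. By \eqref{eq:omega},
\[
|\langle e,\cA\psi\rangle|+|\langle e,q_r\bar\psi\rangle|\leq\|\omega e\|(\bM+C\bL).
\]
For $h$, we use the Cauchy--Schwarz inequality on $(1-\zeta_5)h$, and the duality between $H^{1/2}$ and $H^{-1/2}$ on $\zeta_5h$. This gives
\[
|\langle h,\cA\psi\rangle|+|\langle h,q_r\bar\psi\rangle|\leq C\bZ(\bM+\bL+\bF).
\]
By Lemma \ref{th:comm} and \eqref{eq:far}, it follows that
\[
\bM^2\leq\Big(\frac{C_0}K+C\eps_0\Big)\bM^2+C(\bL+\bZ)(\bM+\bL+\bZ).
\]
We fix $K_0$ such that Lemma \ref{th:virial} applies and $C_0/K_0\leq1/4$. This choice depends only on $d,p,\beta$. For $K\geq K_0$ and $\eps_0$ small enough, we obtain
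\begin{equation}\label{eq:upto}
\bM+\bF\leq C(\bL+\bZ).
\end{equation}

\subsubsection{Control of the lower order terms near the singular point}

Now $\eps_0$ is fixed. We extend $\psi$ and $h$ by zero for $t\notin I$, and we set
\[
U_\lambda=\{t<0,\ \lambda/2\leq\varrho\leq\lambda\},\qquad U_\lambda^*=\{t<0,\ \lambda/4<\varrho<2\lambda\}.
\]

\begin{lem}\label{th:low}
For every $\eta>0$, there exists $\lambda_0\in(0,1/2)$, independent of $t_0$, $\psi$ and $h$, such that for $0<\lambda\leq\lambda_0$,
\[
\|\psi\|_{L^2(U_\lambda)}\leq\eta\,\big\|\lambda|\nabla\psi|+\lambda c|\psi_1|+|\psi|+\lambda|h|\big\|_{L^2(U^*_\lambda)}.
\]
\end{lem}

\begin{proof}
Suppose that the inequality fails along a sequence $(\lambda,\psi,h)$ with $\lambda\to0$; we omit the index. Set $\hbar=\lambda^\kappa$. In the variables $(\tau,y)$ defined by $t=\lambda^{1/\beta}\tau$ and $x=\lambda y$, consider
\[
W_1=\hbar^{-1}\psi_1,\qquad W_2=\psi_2,\qquad H=\lambda h,
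\]
and the coefficients $v_\lambda=\lambda^{1/\beta-1}v$, $c_\lambda=\lambda^{1/\beta-1}c$ and $G_\lambda=\lambda^2G$. By \eqref{eq:close}, these coefficients converge to $v_0$, $c_0$ and $G_0$ with all derivatives, uniformly on $U_1^*$. Note that $\lambda c\psi_1=c_\lambda W_1$. After multiplying $\psi$ and $h$ by a constant, we may assume that $W_1$, $W_2$, $\nabla W_2$ and $H$ are bounded in $L^2(U_1^*)$, and that
\begin{equation}\label{eq:contra}
\hbar\|W_1\|_{L^2(U_1)}+\|W_2\|_{L^2(U_1)}\geq\eta.
\end{equation}

Let $\mathcal O=\{\tau<\tau_0,\ 1/4<\varrho<2\}$, where $\tau_0>0$ is so small that $v_0$, $c_0>0$ and $G_0$ extend smoothly to $\mathcal O$. This open set is connected. In the new variables, $\Lambda=1-\lambda^{2B-2}\eps_0^2\Delta\circ\varrho^{2B}$. Set $\tilde W_j=\Lambda W_j$ and $D_\lambda=\partial_\tau+v_\lambda\cdot\nabla+\frac12\dv v_\lambda$. By \eqref{eq:system}, the equation $\cL\Lambda\psi=\Lambda h$ becomes
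\begin{equation}\label{eq:rescaled}
\begin{aligned}
-D_\lambda\tilde W_2+c_\lambda^2\tilde W_1+\hbar^2(\Delta-G_\lambda)\tilde W_1&=\hbar\lambda\,\Lambda H_1,\\
D_\lambda\tilde W_1+(\Delta-G_\lambda)\tilde W_2&=\lambda\,\Lambda H_2.
\end{aligned}
\end{equation}
These equations hold on all of $\mathcal O$, since $W_1$, $W_2$ and $H$ vanish in a neighborhood of $\{\tau\geq0\}$.

Along a subsequence, $W_j\rightharpoonup W_j^\infty$ in $L^2(\mathcal O)$. We pass to the limit in \eqref{eq:rescaled}, moving all the derivatives to the test function. With $D_0=\partial_\tau+v_0\cdot\nabla+\frac12\dv v_0$, we get $c_0^2W_1^\infty=D_0W_2^\infty$, and then
\[
D_0\big(c_0^{-2}D_0W_2^\infty\big)+\Delta W_2^\infty-G_0W_2^\infty=0\quad\mbox{in }\mathcal O.
\]
This equation is elliptic in $(\tau,y)$, and $W_2^\infty=0$ for $\tau>0$. By elliptic regularity and Proposition \ref{th:classical} (ii), $W_2^\infty=0$.

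It remains to see that the convergence of $W_2$ is strong. Let $\varphi\in C_c^\infty(\mathcal O)$ be equal to $1$ on $U_1$. Then $\varphi W_2$ is bounded in $L^2_\tau H^1_y$, so $\varphi(\tilde W_2-W_2)\to0$ in $L^2_\tau H^{-1}_y$. By the first equation of \eqref{eq:rescaled}, $\partial_\tau(\varphi\tilde W_2)$ is bounded in $L^2_\tau H^{-4}_y$. By the Aubin--Lions lemma, $\varphi\tilde W_2$ is relatively compact in $L^2_\tau H^{-2}_y$. Hence $\varphi W_2\to0$ in this space, and in $L^2_\tau L^2_y$ by interpolation. As $\hbar\to0$, this contradicts \eqref{eq:contra}.
\end{proof}

We multiply the inequality of Lemma \ref{th:low} by $\lambda^{n-1}$, and sum the squares over $\lambda=2^{-j}\lambda_0$, $j\geq0$. This gives
\begin{equation}\label{eq:inner}
\|\ell^{n-1}\psi\,\mathbf 1_{\varrho\leq\lambda_0}\|\leq C\eta(\bM+\bL+\bZ),
\end{equation}
with $C$ independent of $\eta$.

\subsubsection{Control of the lower order terms away from the singular point}

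Assume $|t_0|\leq\frac12\lambda_0^{1/\beta}$, so that $\varrho>\lambda_0$ implies $r\geq\lambda_0/2$. Let $\zeta(r)$ be a cutoff equal to $0$ for $r\leq\lambda_0/4$ and to $1$ for $r\geq\lambda_0/2$. We have
\[
\frac12\frac d{dt}\int|\zeta\psi|^2=\im\int\big(\zeta g+[\cL,\zeta]\psi-c^2\zeta\psi_1\big)\zeta\bar\psi.
\]
By Lemma \ref{th:comm}, the term in parentheses is bounded in $L^2(I\times\R^d)$ by $C(\lambda_0)(\bM+\bL+\bZ)$. As $\psi(t_0)=0$, we deduce that
\begin{equation}\label{eq:outer}
\|\ell^{n-1}\psi\,\mathbf 1_{\varrho>\lambda_0}\|\leq C(\lambda_0)|t_0|(\bM+\bL+\bZ).
\end{equation}
By \eqref{eq:upto}, \eqref{eq:inner} and \eqref{eq:outer},
\[
\bL\leq\big(C\eta+C(\lambda_0)|t_0|\big)(\bL+\bZ).
\]
We choose $\eta$ small, which fixes $\lambda_0$, and then $|t_0|$ small, so that the factor in front is at most $1/2$. Then $\bL\leq\bZ$, and \eqref{eq:upto} gives $\bM+\bL+\bF\leq C\bZ$. This proves Proposition \ref{th:apriori}, and with it Theorem \ref{th:main}. \qed

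\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma \ref{th:agmon}]
Set $X_0=\|\omega\eps^{-1}z\|_{L^2}$ and $X_1=\|\omega\nabla z\|_{L^2}$. We multiply the equation by $\omega^2\bar z$, integrate by parts, and use $2|\nabla\omega|\leq\omega/\eps$. This gives
\[
X_0^2+X_1^2\leq X_0X_1+\|\omega\eps f_0\|_{L^2}X_0+\|\omega f_1\|_{L^2}(X_0+X_1).
\]
The result follows from $X_0^2+X_1^2-X_0X_1\geq\frac14(X_0+X_1)^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{th:weight}]
Let $\delta=K^{-4K}$. With $\mu$ given by Proposition \ref{th:euler}, we set
\[
q^0=\mu^{2K+1}+\delta\mu\varrho^{2K\nu},\qquad q=(1-\zeta_2)q^0+\zeta_2\cdot(Q-1/r),
\]
where $Q=1+\sup\{q^0\ ;\ -1\leq t\leq0,\ r\leq3\}$.

(i) By Proposition \ref{th:euler} and \eqref{eq:n}, $q^0/r$ and $q^0_r$ belong to $\cH^{2n}$. Set $\theta=\mu/\varrho^\nu$, so that $0\leq\theta\leq C_0$. As $\varrho_r\geq0$ and $\mu_r\geq\varrho^{\nu-1}/C_0$, we have
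\begin{equation}\label{eq:qr}
q^0_r\geq C_0^{-1}\varrho^{2n}\big((2K+1)\theta^{2K}+\delta\big)>0.
\end{equation}
By the choice of $Q$, $q_r\geq(1-\zeta_2)q^0_r+\zeta_2r^{-2}$, and (i) follows.

(ii) For $r\leq2$, we have $q=q^0$ and $\varrho\leq C_0\ell$. Since $\dot\mu=0$, and $|\dot\varrho|\leq C_0c_0$ by homogeneity,
\[
q=\varrho^{2n+1}(\theta^{2K+1}+\delta\theta),\qquad|\dot q|\leq C_0K\delta\theta\,c_0\varrho^{2n}.
\]
Distinguishing the cases $\theta\leq K^{-2}$ and $\theta\geq K^{-2}$, we see that $\delta\theta\leq K^{-2}(\theta^{2K}+\delta)$. Both inequalities now follow from \eqref{eq:qr}.
\end{proof}

\end{document}
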